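\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\w}{\omega}
\newcommand{\wh}{\widehat}

\begin{document}

\title[$C^0$-rigidity in dimension four]
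{$C^0$-rigidity of the Hamiltonian diffeomorphism group of closed symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed symplectic four-manifold, a symplectomorphism that is sufficiently $C^0$-close to the identity is symplectically isotopic to it, by an isotopy of small flux. It follows that the identity component of the symplectomorphism group is open and closed in the $C^0$-topology, and that the Hamiltonian diffeomorphism group is $C^0$-closed. In dimension four this answers a question of Lalonde, McDuff and Polterovich and proves the $C^0$-flux conjecture.

The proof requires no knowledge of the symplectic mapping class group. Its main tool is a symplectic version of Kirby's torus trick, applied near the skeleton of the complement of a Donaldson divisor.
\end{abstract}

\maketitle

\section{Introduction}

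Fix a Riemannian distance $d$ on a closed connected symplectic manifold $(M,\w)$, and put $d_{C^0}(f,g)=\max_x d(f(x),g(x))$. A basic problem of $C^0$ symplectic topology is to decide which of the inclusions
\[
\Ham(M,\w)\subset\Symp_0(M,\w)\subset\Symp(M,\w)\subset\Diff(M)
\]
are closed for this metric. Here $\Symp_0$ is the identity component in the smooth topology. The last inclusion is closed by the Eliashberg--Gromov theorem. Closedness of the first is the $C^0$-flux conjecture, which was verified under topological hypotheses in \cite{LMP,Buh}. The middle inclusion is the subject of the following question from \cite{LMP}.

\begin{question}\label{q:main}
If a symplectomorphism is a uniform limit of elements of $\Symp_0(M,\w)$, does it belong to $\Symp_0(M,\w)$?
\end{question}

The answer is yes for surfaces, and whenever symplectic mapping classes are detected by homology. In dimension four they often are not. The first closed four-manifolds of this kind for which the question was answered are the positive rational surfaces of type $\mathbb D$, treated by Atallah, Mak and Wu \cite{AMW}. Their argument uses an explicit description of the symplectic mapping class group, and they ask for cases that can be decided without one. We treat all closed four-manifolds. Fix a norm on $H^1(M;\RR)$.

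\begin{theorem}\label{t:main}
Let $(M,\w)$ be a closed symplectic four-manifold. There are $\epsilon,C>0$ such that every $f\in\Symp(M,\w)$ with $d_{C^0}(f,\id)<\epsilon$ is joined to the identity by a smooth symplectic isotopy whose flux has norm at most $C\,d_{C^0}(f,\id)$.
\end{theorem}

Nothing is assumed about $[\w]$, $c_1$, $b^+$ or $\pi_1$. Let $\overline{\Symp}(M,\w)$ be the group of symplectic homeomorphisms, that is, the closure of $\Symp(M,\w)$ in $\mathrm{Homeo}(M)$.

\begin{corollary}\label{c:main}
Let $(M,\w)$ be a closed symplectic four-manifold, with flux group $\Gamma_\w$.
\begin{enumerate}
\item $\Symp_0(M,\w)$ is open and closed in $\Symp(M,\w)$ for the $C^0$-topology.
\item The flux homomorphism $\Symp_0(M,\w)\to H^1(M;\RR)/\Gamma_\w$ is $C^0$-continuous, and $\Ham(M,\w)$ is $C^0$-closed in $\Diff(M)$. In particular, the $C^0$-flux conjecture holds for $(M,\w)$.
\item The projection of $\Symp(M,\w)$ to its smooth mapping class group extends to a locally constant homomorphism on $\overline{\Symp}(M,\w)$. Thus two symplectomorphisms that are isotopic through symplectic homeomorphisms are symplectically isotopic.
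\end{enumerate}
\end{corollary}

\subsection*{Relations to other works}

Corollary \ref{c:main} contains the main theorem of \cite{AMW}. The injectivity in (3) was studied by Jannaud \cite{Jan1,Jan2}, who used Floer theory to prove it for certain groups generated by Dehn twists in Liouville domains.

Several ideas below come from earlier work. We decompose $M$ into a skeleton and a neighborhood of a divisor, following Donaldson \cite{Don}, Biran \cite{Bir} and Giroux \cite{Gir17}. For irrational $[\w]$ we use Opshtein's singular polarizations \cite{Ops}. Coffey \cite{Cof} first studied $\Symp(M,\w)$ through such a decomposition, and Section \ref{s:stab} is a normal crossing counterpart of his analysis of disc bundles. The splitting of a Weinstein manifold in Section \ref{ss:bisection} is a version of the bisections of Islambouli and Starkston \cite{IS}. Placing a Lagrangian in a hypersurface foliated by holomorphic curves is the method of Eliashberg--Polterovich \cite{EP} and Dimitroglou Rizell--Goodman--Ivrii \cite{DGI}. Finally, the idea of closing up a small embedding, extending it without control, and then passing to a cover is Kirby's \cite{Kir}.

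\subsection*{Roadmap of the proof}

In Section \ref{s:prelim} we find a symplectic normal crossing divisor whose complement is Weinstein. Let $K$ be its skeleton and $\wh W$ its completion. Section \ref{s:stab} shows that a symplectomorphism which is the identity near $K$ is isotopic to the identity. It remains to straighten $f$ near $K$.

There is a simple criterion for a compactly supported symplectomorphism of $\wh W$ to be isotopic to the identity: it suffices that it keep the co-cores of the $2$-handles inside a certain open set (Corollary \ref{c:criterion}). We therefore want to extend the germ of $f$ along $K$ to such a map. The difficulty is that the co-cores are noncompact, and extensions produced by holomorphic curves come with no $C^0$ estimate.

We arrange that the ends of the co-cores lie in a Lagrangian cone $G\times(0,\infty)$ over a Legendrian graph $G$. We bend a short piece of this cone into a copy of $G\times S^1$. The germ of $f$ along this copy extends, with no control, to a compactly supported symplectomorphism of a model $F\times T^*S^1$ (Theorem \ref{t:periodic}). Its lift to the infinite cyclic cover moves points a bounded distance. The bound depends on $f$, but the cone is infinitely long, so we can pass from $f$ to the identity far enough out that the bound does not matter. This is done in Section \ref{s:small}.

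\section{Subcritical manifolds and polarizations}\label{s:prelim}

\subsection{Preliminaries}

We write $S^1=\RR/\ZZ$ and give $T^*S^1$ the Liouville form $-p\,dq$. An element of $\Symp_c(O)$ is \emph{trivial in $O$} if it is joined to the identity by a symplectic isotopy supported in a compact subset of $O$.

A \emph{Liouville manifold} $(E,\lambda)$ is the completion of a connected Liouville domain. We denote the Liouville field by $Z$ and its flow by $Z^t$. A \emph{domain of $E$} is a Liouville domain $V\subset E$ whose completion is $E$, and the \emph{skeleton} is $\bigcap_t Z^{-t}(V)$. A symplectic embedding $f$ is \emph{exact} if $f^*\lambda-\lambda$ is exact. The symbol $(F,\lambda_F)$ always denotes a Liouville manifold of dimension two, and $G$ denotes its skeleton. We use the following facts.

\begin{enumerate}[(L1)]
\item If $\lambda_0,\lambda_1$ are homotopic Liouville forms on a domain with connected boundary, there is a diffeomorphism of the completions pulling $\lambda_1$ back to $\lambda_0+dH$, with $H$ compactly supported \cite[Proposition 11.8]{CE}.
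\item A four-dimensional Weinstein domain with no critical points of index $2$ has completion symplectomorphic to some $F\times\CC$ \cite[Section 14.4]{CE}.
\item An open subset of $E$ that contains the skeleton and is invariant under the negative flow is exhausted by domains of $E$. Indeed, it is the region below a lower semicontinuous function on the space of trajectories.
\item If $V$ is a domain of $E$ and $g\in\Symp_c(\Int V)$ is trivial in $E$, then it is trivial in $\Int V$. To see this, follow the path $Z^{-t}gZ^t$ and then the conjugated isotopy.
\end{enumerate}

\begin{definition}
An open symplectic four-manifold $O$ is \emph{subcritical} if every compact subset lies in the interior of a compact $V\subset O$ which, for some primitive of $\w|_V$, is a Liouville domain with completion symplectomorphic to some $F\times\CC$.
\end{definition}

By (L1)--(L3), $O$ is subcritical in the following situation.
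\begin{equation}\label{e:crit}
\parbox{0.85\textwidth}{For some primitive on $O$, every backward Liouville trajectory enters a fixed Liouville domain, which is homotopic to a Weinstein domain with no critical points of index $2$.}
\end{equation}

We also use holomorphic planes in four-manifolds with a negative cylindrical end. Almost complex structures are compatible with the symplectic form and cylindrical on the end. Compactness, including neck stretching, is provided by \cite{BEHWZ}. Let $u$ be a plane asymptotic to a simple Reeb orbit $\gamma$.

\begin{enumerate}[(H1)]
\item If $\gamma$ is Morse--Bott, the end of $u$ is a graph over the trivial cylinder. It decays exponentially with all derivatives, uniformly and smoothly in compact regular families \cite{Bou}. Cutting off the graph far down makes it equal to the trivial cylinder. This change is $C^1$-small in the cylindrical metric, also in the parameter, so the plane remains symplectic. We call this \emph{straightening}.
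\item Suppose $u$ is embedded, and frame $\gamma$ by a trivialization of the normal bundle of $u$. If $\gamma$ is nondegenerate with Conley--Zehnder index $1$, then $u$ has index $0$ and normal Chern number $c_N=-1$. If $\gamma$ lies in a Morse--Bott circle with perturbed indices $0$ and $1$, then $u$ has index $0$ and $c_N=-1$ when the orbit is fixed, and index $1$ and $c_N=0$ when it is free. In all these cases $u$ is regular for every $J$, and in the last case nonzero normal deformations vanish nowhere \cite[Theorem 1 and Section 2]{Wen1}.
\item For nondegenerate orbits there is a homotopy invariant pairing $u*u'$, which for distinct simple curves is at least the number of their intersection points. It is the usual intersection number if the asymptotic orbits are distinct. Our plane $u$ is embedded if and only if $u*u=c_N(u)$ \cite{Sie}.
\end{enumerate}

\subsection{Fillings of product type}

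The next statement is a version, relative to the boundary, of results of Gromov, McDuff, Eliashberg and Wendl \cite{Gro,McD,Eli,Wen2}; see also \cite{Ev}. We prove the precise form that we need.

\begin{proposition}\label{p:filling}
Let $E=F\times Q$ with the product symplectic form $\w_0$, where $Q=\CC$ or $T^*S^1$. Let $\lambda$ be any primitive making $E$ a Liouville manifold, and $V$ a domain of $(E,\lambda)$. Let $X$ be a compact exact symplectic four-manifold, and $j$ a symplectomorphism from a collar of $\partial V$ onto a collar of $\partial X$. If $Q=T^*S^1$, assume in addition that
\begin{itemize}
\item $F$ has one end,
\item $j_*\lambda$ extends to a primitive on $X$, and
\item $j^{-1}$ extends to a continuous map $k:X\to E$.
\end{itemize}
Then there is a symplectomorphism $V\to X$ equal to $j$ near $\partial V$. If $Q=\CC$, every element of $\Symp_c(\Int V)$ is trivial in $\Int V$.
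\end{proposition}

\begin{proof}
Put $\wh X=X\cup_j(E\setminus V)$, and extend $k$ by the identity. For the first assertion it suffices to find a symplectomorphism $\Phi:E\to\wh X$ that is the identity at infinity. Indeed, $j_*\lambda$ then extends to a primitive on $\wh X$ also when $Q=\CC$: the form $\Phi_*\lambda-j_*\lambda$ is closed on the cylindrical end and zero far out, hence exact on the end. If $Z_X$ is the Liouville field of this primitive, $Z_X^{-t}\Phi Z^t$ is the required map for large $t$.

\emph{Step 1: a ruling.} Compactify $F$ to a closed Riemann surface $\Sigma=F\cup B$. Compactify $Q$ to $S^2$ by adding $\infty$, or $0$ and $\infty$. This compactifies $\wh X$ to a closed manifold $\overline X$ by adding spheres $S_b=\{b\}\times S^2$, $b\in B$, and one or two sections. All these curves have square zero. Choose a compatible $J$ which is the product structure outside a compact subset of $\wh X$. It is tamed on $\overline X$ by a form obtained by changing the area forms of $F$ and $Q$ far out.

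Consider a stable genus zero curve in the class $[S_b]$. By positivity of intersections, a nonconstant component either covers one of the $S_b$ or misses all of them. In the second case it meets a section, by exactness. When there are two sections, it has the same intersection number with both, as one sees by evaluating $k^*[dq]$ on its boundary circles. So every component meets $\Sigma\times\{\infty\}$ positively. Hence there is only one component, and it is simple. By \cite{Gro,McD}, these spheres are the fibers of a smooth fibration $\pi:\overline X\to\Sigma$, which we normalize to be the identity on $\Sigma\times\{\infty\}$. Near the $S_b$ it is the standard projection.

\emph{Step 2: making the ruling standard at infinity.} For $\zeta$ near a puncture of $Q$, the curve $\Sigma\times\{\zeta\}$ is holomorphic. So $\psi_\zeta=\pi(\cdot,\zeta)$ is a diffeomorphism of $\Sigma$, equal to the identity near $B$. We have $\psi_\infty=\id$. If $Q=T^*S^1$, the $F$-component of $k$, restricted to the fibers over a loop, shows that $\psi_0$ acts trivially on $\pi_1(F)$ with base point near $B$. As $F$ has one end, $\psi_0$ is isotopic to the identity relative to a neighborhood of $B$.

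Replace $\psi_\zeta$ far out in $Q$ by a family that is eventually the identity. Its $\zeta$-derivative can be made as small as we like in the flat metric of $Q$, so the new fibers are symplectic in $\wh X$. Now $\pi:\wh X\to F$ has symplectic fibers and is the standard projection outside a compact set.

\emph{Step 3: a smooth trivialization.} The group $\Diff_c(\CC)$ is contractible. The group $\Diff_c(T^*S^1)$ has contractible components, distinguished by the winding number of the image of a cotangent fiber. In the second case $k^*[dq]$ selects one component of the space of trivializations of each fiber of $\pi$. So in both cases there is a fiber-preserving diffeomorphism $\Psi:E\to\wh X$ equal to the identity at infinity.

\emph{Step 4: Moser's argument.} Let $\w_1$ be the pullback of the symplectic form by $\Psi$, and let $\sigma=d\lambda_F$. The form $\w_1-\w_0$ has a compactly supported primitive, either by hypothesis or because $H^2_c(F\times\CC)=0$. Both forms are positive on the fibers. So, for large $c$, the piecewise linear path
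\[
\w_0,\qquad \w_0+c\sigma,\qquad \w_1+c\sigma,\qquad \w_1
\]
consists of symplectic forms. Write it as $\w_0+c(t)\sigma+d\beta_t$ with $\beta_t$ compactly supported, and pull it back by $Z_F^{-\log(1+c(t))}\times\id$. This gives a path of symplectic forms from $\w_0$ to $\w_1$, differing from $\w_0$ by differentials of compactly supported forms. Moser's argument corrects $\Psi$ to the desired $\Phi$.

\emph{Step 5: connectedness.} Let $Q=\CC$ and $g\in\Symp_c(E)$. Apply Steps 1--4 to $\wh X=E$ and a path $J_s$ from the product structure $J_0$ to $g_*J_0$. Step 2 changes nothing at $s=0,1$. In Step 3 the choices form a contractible space, so we may take $\Psi_0=\id$ and $\Psi_1=g$. In Step 4 we take primitives that vanish at $s=0,1$. Then $\Phi_s$ joins $\id$ to $g$, and (L4) finishes the proof.
\end{proof}

\begin{corollary}\label{c:extension}
\leavevmode
\begin{enumerate}
\item If $O$ is subcritical, every element of $\Symp_c(O)$ is trivial in $O$.
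\item Let $O$ be an exact symplectic four-manifold, and $A\subset O$ a closed set with $O\setminus A$ subcritical. Let $e$ be a symplectic embedding of a neighborhood of $A$ into $O$, equal to the inclusion outside a compact subset of $O$. Then some $h\in\Symp_c(O)$ agrees with $e$ near $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate. For (2), shrink the neighborhood so that the points moved by $e$, and their images, lie in the interior of a compact set $C$. Extend $e$ by the identity on $O\setminus C$. This gives a symplectic embedding $j$ defined outside a compact subset of $O\setminus A$. Enclose that subset in the interior of a domain $V\subset O\setminus A$ as in the definition. Then $X=O\setminus j(O\setminus V)$ is a compact exact manifold with boundary $j(\partial V)$, and Proposition \ref{p:filling} extends $j|_{O\setminus V}$ over $V$.
\end{proof}

\subsection{A criterion for Weinstein manifolds}\label{ss:bisection}

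\begin{proposition}\label{p:bisection}
Every four-dimensional Weinstein domain is homotopic to one whose completion $(\wh W,\lambda)$ has the following properties. Let $K$ be the skeleton, and let $\Delta$ be the union of the co-cores, that is, of the unstable manifolds of the critical points of index $2$. There are flow-invariant open sets $\cC\subset U\subset\wh W$ such that:
\begin{enumerate}
\item $\Delta\subset U$, and the manifolds $U$, $U\setminus\Delta$ and $\wh W\setminus\Delta$ are subcritical;
\item $\cC\cap K=\emptyset$, and $(\cC,\lambda)=(F\times(0,\infty)_q\times\RR_p,\ \lambda_F+q\,dp)$, where $F$ has one end and positive genus;
\item the closed set $A=K\cup(G\times(0,\infty)\times\{0\})$ contains $\Delta$, and $\wh W\setminus A$ is subcritical.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $F\times\RR$ the contact form $\lambda_F+dz$. Its symplectization is $(F\times(0,\infty)_r\times\RR_z,\ \lambda_F+r\,dz)$, which is symplectomorphic to $F\times\CC$. The contact vector field $v=Z_F+z\partial_z$ contracts $F\times\RR$ to $G\times\{0\}$ in negative time. We note the following.
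\begin{equation}\label{e:basin}
\parbox{0.85\textwidth}{Suppose a compact set contains $G\times\{0\}$ and is invariant under the negative flow of $v$. Then a germ of contact embedding along it, into any contact three-manifold, extends to $F\times\RR$.}
\end{equation}
To see this, extend the image of $v$ to a compactly supported contact vector field, and transport the germ by the two flows. Call a contact embedding $F\times\RR\to Y$ a \emph{page} if, for a domain $F_0$ of $F$, the image of $F_0\times\{0\}$ is a page of a smooth open book on $Y$.

\emph{Construction.} Up to homotopy, the domain is obtained from a domain $W'$ with only $0$- and $1$-handles by attaching $2$-handles along a Legendrian link $\Lambda'\subset Y'=\partial W'$. By Giroux's theorem, $\Lambda'$ lies in a Legendrian graph $G$ whose ribbon is a page of a supporting open book \cite{Gir02}, \cite[Section 4]{Etn}. After stabilizing, the ribbon has connected boundary and positive genus. A neighborhood of $G$ is contactomorphic to a neighborhood of $G\times\{0\}$ in $F\times\RR$, where $F$ is a Weinstein surface with a source at each vertex and a saddle on each edge. By \eqref{e:basin} we get a page $F\times\RR\subset Y'$ with $\Lambda'\subset G\times\{0\}$. Attach standard handles along thin neighborhoods of $\Lambda'$ inside this page. Let $U$ be the union of $\Delta$ and of all trajectories through the page. It is open.

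\emph{Proof of (1).} The manifold $\wh W\setminus\Delta$ is the completion of $W'$, and $U\setminus\Delta$ is the symplectization of $F\times\RR$. So both are subcritical.

On $U$ consider the primitive $\lambda+d(\beta(r)z)$. Here $\beta$ vanishes unless $r$ is small, $r+\beta=(r-r_0)/2$ for $r\le2r_0$, and $r+\beta>0$ for $r>r_0$. On $U\setminus\Delta$ its Liouville field is
\[
Z_F+(r+\beta)\partial_r-\beta'z\,\partial_z .
\]
Every backward trajectory converges to a zero. The corresponding Weinstein domain is a domain of $F\times\CC$ with the $2$-handles attached along $\Lambda'$. Choose a saddle $y_i$ of $Z_F$ on each component $\Lambda'_i$. The unstable manifold of $(y_i,r_0,0)$ meets the core of the $i$th handle transversally in one trajectory, and misses the other cores. So all $2$-handles cancel \cite[Proposition 12.22]{CE}, and $U$ is subcritical by \eqref{e:crit}.

\emph{Proof of (2).} Let $Y$ be the contact manifold of trajectories in $\wh W\setminus K$. Let $Y_U\subset Y$ consist of the trajectories in $U$, and $\Lambda\subset Y_U$ of those in $\Delta$. The flow identifies $Y\setminus\Lambda$ with $Y'\setminus\Lambda'$. The map $(x,z)\mapsto(Z_F^z(x),e^z)$ is a contactomorphism $F\times\RR\to F\times(0,\infty)$, so it gives a contact embedding into $Y_U$. This is a page of $Y$, since surgery on curves in a page, with framing one less than the page framing, only changes the monodromy by Dehn twists.

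The link $\Lambda'\times\{1\}$ is Legendrian isotopic to $\Lambda$ in $Y_U$. First translate it to a small Reeb push-off of $\Lambda'$. Then use the model handle $(\RR^2_a\times\RR^2_b,\ 2b\cdot da+a\cdot db)$. There the push-off is $\{|a|=1,\ b=z_1a\}$. It flows to a member of the Legendrian family $\{|b|=1,\ a=tb\}$, and $t=0$ gives $\Lambda$. Move the new page by a compactly supported contact isotopy of $Y_U$ extending this isotopy. Its graph $G$ now contains $\Lambda$. Let $\cC$ be the union of the trajectories in this page. This proves (2), and also $\Delta\subset A$.

\emph{Proof of (3).} The manifold $\wh W\setminus A$ is the symplectization of $Y\setminus G$. Let $B_0$ be $F_0\times[-1,1]$ with corners rounded transversally to $v$. Its boundary is convex, with dividing set $\partial F_0\times\{0\}$. Let $B_t$ be its image under the negative flow. The complements of the $B_t$ exhaust $Y\setminus G$.

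Since we have a page, $Y\setminus\Int B_t$ with its dividing set is diffeomorphic to $B_0$. It is tight because $Y$ is fillable. A tight contact structure on this handlebody with this dividing set is determined up to isotopy by the characteristic foliation of the boundary \cite{Tor}. That foliation can be prescribed by a $C^0$-small isotopy of the boundary \cite{Gir91}. So every compact subset of $Y\setminus G$ lies in an open subset contactomorphic to $\Int B_0$. By \eqref{e:basin}, it lies in one contactomorphic to $F\times\RR$. Taking symplectizations proves (3).
\end{proof}

\begin{corollary}\label{c:criterion}
If $h\in\Symp_c(\wh W)$ satisfies $h(\Delta)\subset U$, then $h$ is trivial in $\wh W$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{c:extension}(2) to $\Delta\subset U$. We get $h_1\in\Symp_c(U)$ that agrees with $h$ near $\Delta$. Then $h_1^{-1}h\in\Symp_c(\wh W\setminus\Delta)$. Both $h_1$ and $h_1^{-1}h$ are trivial by Corollary \ref{c:extension}(1).
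\end{proof}

\subsection{Polarizations with Weinstein complement}

\begin{definition}\label{d:pol}
A \emph{polarization} of a closed symplectic four-manifold $(M,\w)$ consists of a connected union $D=D_1\cup\dots\cup D_n$ of connected closed symplectic surfaces of positive genus, weights $a_i>0$, and a primitive $\lambda$ of $\w$ on $M\setminus D$, satisfying the following.
\begin{enumerate}[(P1)]
\item For some $\eta\in(0,1)$, each $D_i$ has a disc bundle neighborhood $\pi_i:N_i=\{\rho_i<\eta a_i\}\to D_i$ with a connection form $\alpha_i$, on which $\w=\pi_i^*\w+d(\rho_i\alpha_i)$. No three of the $N_i$ meet. Each component of $N_i\cap N_j$ is a bidisc on which $\pi_i,\pi_j$ are the two projections, $\alpha_i=d\theta_i$ and $\alpha_j=d\theta_j$.
\item On $N_i$ we have $\lambda=(\rho_i-a_i)\alpha_i+\pi_i^*\beta_i$. The form $\beta_i$ equals $(\rho_j-a_j)d\theta_j$ on $D_i\cap N_j$, and vanishes at some point $x_i\in D_i\setminus\bigcup_{j\ne i}\overline{N_j}$.
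\end{enumerate}
\end{definition}

On $N=\bigcup N_i$ put $m=\min_i\rho_i/a_i$. Since $Z\rho_i=\rho_i-a_i<0$, the complement of $\{m<\eta/2\}$, with its corners rounded torus-invariantly, is a Liouville domain $W$. The flow embeds $M\setminus D$ in its completion $\wh W$. We denote the skeleton by $K$.

\begin{proposition}\label{p:pol}
Every closed symplectic four-manifold has a polarization for which $(\wh W,\lambda)$ is as in Proposition \ref{p:bisection}.
\end{proposition}

\begin{proof}
\emph{Step 1: the divisor.} Choose a lattice simplex in $H^2(M;\RR)$ whose interior contains a closed fundamental domain of the integral lattice. Translating it, we write for each integer $k>0$
\[
k[\w]=\sum a_ic_i,\qquad \sum a_i=1,
\]
with $c_i$ integral, $c_i-k[\w]$ bounded, and the $a_i$ bounded below by a positive constant. Let $L_i$ be a Hermitian line bundle with curvature $-2\pi\sqrt{-1}\,(k\w+h_i)$, where $h_i$ is the harmonic representative of $c_i-k[\w]$. Note that $\sum a_ih_i=0$.

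Fix a compatible $J$ and use the metric $k\w(\cdot,J\cdot)$. All constants in Steps 1 and 2 are independent of $k$. The sums $\bigoplus_{i\in I}L_i$ are asymptotically very ample and locally splittable in the sense of \cite{Aur}. We apply \cite[Theorem 1.1]{Aur} to their zero sections in turn, with successively smaller perturbations. For large $k$ this gives sections $s_i$ of $L_i$ and $\delta>0$ such that
\begin{itemize}
\item $|s_i|_{C^2}=O(1)$ and $|\bar\partial s_i|_{C^1}=O(k^{-1/2})$;
\item wherever $s_I=(s_i)_{i\in I}$ has norm at most $\delta$, the derivative $\nabla s_I$ has a right inverse of norm at most $1/\delta$.
\end{itemize}
The surfaces $D_i=s_i^{-1}(0)$ are symplectic and transverse, with no triple points. Put
\begin{equation}\label{e:log}
\phi=-\frac1{2\pi}\sum a_i\log|s_i|,\qquad
\lambda=-\frac1{2\pi}\sum a_i\operatorname{Im}\frac{\nabla s_i}{s_i}.
\end{equation}
Then $d\lambda=k\w$. Rescaling $\w$ is harmless, so we work with $k\w$.

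\emph{Step 2: the complement is Weinstein.} The form $\lambda+d\phi\circ J$ is a linear combination of the real and imaginary parts of the $\bar\partial s_i/s_i$. Hence, with $\mu=\max_i|s_i|^{-1}$,
\[
|Z-\nabla\phi|\le Ck^{-1/2}\mu .
\]
Transversality for $I=\{i:|s_i|<\delta/2\}$, a set with at most two elements, gives $|d\phi|\ge c\mu-C$. So there is $C_0$ such that, for large $k$, we have $|d\phi|\ge1$ and $d\phi(Z)>0$ on $\{\phi\ge C_0\}$.

On $\{\phi\le C_0\}$ the function $\mu$ is bounded, so $\lambda+d\phi\circ J$ is $O(k^{-1/2})$ in $C^1$. For large $k$, the linear path from $\lambda$ to $-d\phi\circ J$ is therefore a Liouville homotopy on this domain, and $\w_\phi=-d(d\phi\circ J)$ tames $J$. The Liouville field $Z_\phi$ of the endpoint satisfies $d\phi(Z_\phi)=\w_\phi(Z_\phi,JZ_\phi)$. Perturbing $\phi$ to a Morse function gives a Weinstein structure.

The same argument for a single $s_i$ shows that $M$ is obtained from a tubular neighborhood of $D_i$ by attaching handles of index at least $2$. So $D_i$ is connected. It has positive genus for large $k$, by adjunction. Fix such a $k$ and write $\w$ for $k\w$.

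\emph{Step 3: the normal form} (compare \cite[Section 5]{McL}). Keep $D$ and the bundles with their connections fixed, and let $\w$, $(s_i)$ and the primitive $\lambda$ vary. Call these data \emph{admissible} if
\begin{itemize}
\item each $s_i$ vanishes transversally, exactly along $D_i$;
\item $\lambda$ differs from the expression \eqref{e:log} by a form that is smooth on $M$;
\item at each $x\in D$, the maps $\nabla s_i(x)$ with $x\in D_i$ are complex linear for some $\w$-tame complex structure on $T_xM$.
\end{itemize}
The data of Step 1 are admissible for large $k$. Given admissible data and $x\in D$, write the $s_i$ vanishing at $x$ in unitary frames, and complete them to complex coordinates whose complex structure $J'$ is tame. Then $\lambda=-d\phi\circ J'+O(1)$ near $x$, while $|d\phi|\to\infty$ at $D$. Hence
\begin{equation}\label{e:pole}
d\phi(Z)\ge c|d\phi|^2-C|d\phi|>0\quad\text{near }D,
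\end{equation}
uniformly in compact families. So a path of admissible data gives a Liouville homotopy of large sublevel sets of $\phi$. We use three such paths.

First, near a double point take the coordinates $(s_i,s_j)$. We deform $\w$ there, by differentials of forms with small support and through forms taming $J'$, until it is standard at the double point. To do so, divide the linear path between the two constant forms into short steps. At each step add $d(\chi\beta)$, where $\beta$ is the linear primitive of the increment and $\chi$ is a rescaled cut-off function on a ball in which the current form is nearly constant. By Moser's theorem the new form is diffeomorphic to the old one. Now the $D_i$ are $\w$-orthogonal, and the neighborhood theorem for orthogonal configurations gives (P1) \cite{GS,McL}.

Second, the unitary part of $\nabla s_i$ identifies the normal bundle of $D_i$ with $L_i|_{D_i}$. Extend this to a unitary identification of $L_i|_{N_i}$ with the pullback of the normal bundle. Near $D_i$, deform $s_i$ linearly to the tautological section. This path is admissible because the $D_i$ are orthogonal.

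Third, forms $\beta_i$ with the behavior at the double points required in (P2), and with $d\beta_i=\w|_{D_i}+a_id\alpha_i$, exist because $\w(D_i)=\sum_ja_jD_i\cdot D_j$. They define a primitive $\lambda_N$ on $N\setminus D$, and $\lambda-\lambda_N$ extends to a smooth closed form on $N$. Every class in $H^1(N;\RR)=H^1(D;\RR)$ is represented by closed forms on the $D_i$ that vanish near the double points. After adding such forms to the $\beta_i$, and exact forms to arrange $\beta_i(x_i)=0$, we have $\lambda-\lambda_N=dH$ near $D$. Subtract the differential of a cut-off of $H$ from $\lambda$, and decrease $\eta$. This gives (P2).

Thus $(W,\lambda)$ is homotopic to a Weinstein domain. By (L1), $(\wh W,\lambda+dH)$ is as in Proposition \ref{p:bisection} for some compactly supported $H$. The isomorphic form $\lambda+d(e^{-t}H\circ Z^t)$ agrees with $\lambda$ on $N$ for large $t$, and we replace $\lambda$ by it.
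\end{proof}

\section{$\Stab(K)$ is connected}\label{s:stab}

Fix a polarization. Let $\Stab(K)=\Symp_c(M\setminus K)$ be the group of symplectomorphisms that are the identity near the skeleton. No $C^0$ assumption is made in this section.

\begin{theorem}\label{t:stab}
Every $g\in\Stab(K)$ is trivial in $M\setminus K$.
\end{theorem}

The manifold $M\setminus K$ has a negative cylindrical end over $\partial W$. It deformation retracts to $D$, so it is aspherical. Since $\beta_i(x_i)=0$, the field $Z$ is tangent to the disc $\pi_i^{-1}(x_i)$. Flowing this disc backwards gives a properly embedded symplectic plane $P_i\subset M\setminus K$ of area $a_i$. Put $P=\bigcup P_i$. The theorem follows from Corollary \ref{c:extension}(1) and the two lemmas below.

\subsection{Moving the planes back}

\begin{lemma}
Every $g\in\Stab(K)$ is isotopic, with compact support in $M\setminus K$, to a symplectomorphism that is the identity near $P$.
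\end{lemma}

\begin{proof}
Let $Y=Z^{-t}(\partial W)$, with $t$ so large that $g$ is the identity near $Y$ and below it. If a loop $\gamma\subset Y$ is contractible in $M\setminus K$, let $\nu(\gamma)\in\ZZ^n$ list the intersection numbers of the $D_j$ with a disc in $M\setminus K$ bounded by $-\gamma$. This is well defined by asphericity.

Let $v_i$ generate the rotation of the fibers of $N_i$. The closed Reeb orbits of $\partial W$ are the closed orbits of the fields $-(n_iv_i+n_jv_j)$ that occur as its characteristic directions, with integers $n_i,n_j\ge0$. Hence
\begin{equation}\label{e:nu}
\nu(\gamma)\text{ is defined, is nonzero, and has nonnegative entries}
\end{equation}
for every closed Reeb orbit of $Y$. The orbits for which $\nu(\gamma)$ is the $i$th basis vector are the simple fibers over $D_i$, and they all have the same action. One of them is $\gamma_i=P_i\cap Y$.

We perturb $Y$ along the flow in two stages. First multiply the contact form by $1+\delta\sum b_i$, where $b_i$ is pulled back from a bump function on $D_i$ with a unique, nondegenerate maximum at $x_i$. Then make a much smaller generic perturbation away from the $\gamma_i$. All orbits are now nondegenerate. Those of action at most $\max a_j$ are close to unperturbed orbits, so they satisfy \eqref{e:nu}. Among these, $\gamma_i$ has strictly larger action than any other orbit with the same $\nu$. Its Conley--Zehnder index in the normal framing of $P_i$ is $1$.

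Choose $J_0$ making $P$ holomorphic, and a path $J_s$ to $J_1=g_*J_0$, all equal to one cylindrical structure below $Y$. Consider the pairs $(s,u)$, where $u$ is a $J_s$-plane asymptotic to $\gamma_i$. By asphericity every such plane is homotopic to $P_i$. So it has area $a_i$, and $u*u=c_N(u)=-1$. By (H2) and (H3), $u$ is embedded and regular, and it is the only such plane for $J_s$. Planes with different $i$ are disjoint.

We claim that this space of pairs is compact. The orbits in a limit building have action at most $a_i$. The top level contains no nonconstant closed sphere. Capping the ends of a top component gives a null-homotopic sphere, so the intersection vector of that component with $D$ is the sum of the $\nu(\gamma)$ over its ends. The total is $\nu(\gamma_i)$. By \eqref{e:nu}, the top level is a single plane, asymptotic to an orbit $\gamma$ with $\nu(\gamma)=\nu(\gamma_i)$. The action of $\gamma$ is at least that of $\gamma_i$. So $\gamma=\gamma_i$ and there are no lower levels.

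We obtain a smooth family of disjoint embedded planes from $P$ to $g(P)$. After straightening by (H1), it is constant outside a compact set.

The rest is standard; compare \cite{Ev}. By Stokes' and Moser's theorems the family has symplectic parametrizations that are constant outside a compact set. As $H^1_c(\RR^2)=0$, it extends to a compactly supported Hamiltonian isotopy. So we may assume that $g(P)=P$. The group $\Symp_c(P_i)$ is connected. So is the group of compactly supported gauge transformations of the normal bundle, since $\pi_2(\mathrm{SL}_2(\RR))=0$. We may therefore assume that $g$ is the identity to first order along $P$. A final isotopy, given by the symplectic neighborhood theorem, makes it the identity near $P$.
\end{proof}

\subsection{The complement of the planes}

\begin{lemma}
The manifold $M\setminus(K\cup P)$ is subcritical.
\end{lemma}

\begin{proof}
Choose a primitive $\lambda_i$ of $\w$ on $D_i\setminus\{x_i\}$ as follows. On each disc of $D_i\cap N_j$ take $\rho_j\,d\theta_j$. (If there is no such disc, start from any small disc.) Attach thin Weinstein $1$-handles to these discs until the complement is a disc around $x_i$. Extend $\lambda_i$ over this punctured disc without zeros, so that it equals $(\rho-\w(D_i))\,d\theta$ in symplectic polar coordinates at $x_i$. Let $\varphi_i$ be a Lyapunov function for $\lambda_i$, equal to $\rho_j$ on $D_i\cap N_j$.

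The forms $\rho_i\alpha_i+\pi_i^*\lambda_i$ agree on the bidiscs, and so define a smooth primitive $\lambda'$ on $N\setminus P$. On $N_i$, its Liouville field $Z'$ is $\rho_i\partial_{\rho_i}$ plus a positive multiple of the horizontal lift of the Liouville field of $\lambda_i$. The functions $\rho_i+\varphi_i\circ\pi_i$ patch to a Lyapunov function with critical points of index at most $1$. Remove thin tubes around the $P_i$ from $\{m\le\eta/4\}$ and round the corners. After adjusting the function near the boundary, we obtain a Weinstein domain with no critical points of index $2$.

We now extend $\lambda'$. On $N_i$ we have $Z(a_i-\rho_i)=a_i-\rho_i$, so the set $\{\rho_i/a_i=m\}$ is invariant under the flow of $Z$ within $N$. Let $C_i$ be its backward saturation. The $C_i$ cover $M\setminus K$. The flow extends $v_i$ and $\rho_i$ to $C_i$, with
\[
\iota_{v_i}\w=-d\rho_i,\qquad \lambda(v_i)=\rho_i-a_i ,
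\]
and it extends $m$ to a proper function $M\setminus K\to[0,1)$. Let $R:M\setminus K\to N$ be an embedding that is the identity outside $W$ and compresses the negative end $(-\infty,0]\times\partial W$ in its first coordinate. It preserves $P$, and it preserves $v_i$ on $C_i$. The form $\lambda'-\lambda$ is closed and takes the value $a_i$ on $v_i$. Replace $\lambda'$ by
\[
\lambda+R^*(\lambda'-\lambda).
\]
This is a primitive on $M\setminus(K\cup P)$, unchanged outside $W$. On $C_i$ it satisfies $Z'\rho_i=\lambda'(v_i)=\rho_i$. So $m$ decays like $e^{-t}$ along backward trajectories of $Z'$.

Near $P_i$ we have $\lambda'=-c\,d\arg\zeta$ plus a smooth form, where $c>0$ and the complex function $\zeta$ cuts out $P_i$ transversally and positively. As in \eqref{e:pole}, $Z'|\zeta|<0$ near any compact part of $P_i$. So backward trajectories stay away from $P$, exist for all time, and enter the domain above. Now apply \eqref{e:crit}.
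\end{proof}

\section{$C^0$ small symplectomorphisms cannot knot the skeleton}\label{s:small}

\begin{theorem}\label{t:skeleton}
Let $\wh W$ be as in Proposition \ref{p:bisection}, and let $W$ be a domain of it. There is $\epsilon>0$ with the following property. Every exact symplectic embedding $f:W\to\wh W$ within $C^0$-distance $\epsilon$ of the inclusion agrees near $K$ with some $h\in\Symp_c(\Int W)$ that is trivial in $\Int W$.
\end{theorem}

We first solve an extension problem in a model, and then deduce the theorem by the torus trick.

\subsection{The periodic model}

Let $F$ have one end and positive genus. Put $E=F\times T^*S^1$ and $\lambda=\lambda_F-p\,dq$. The skeleton is $L=G\times S^1\times\{0\}$.

\begin{theorem}\label{t:periodic}
For every neighborhood $O$ of $L$ there is $\epsilon>0$ such that every exact symplectic embedding $f:O\to E$ within $\epsilon$ of the inclusion agrees near $L$ with an element of $\Symp_c(E)$.
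\end{theorem}

We will place $f(L)$ in a hypersurface foliated by symplectic copies of $F$, and apply Proposition \ref{p:filling} to its two sides.

\subsubsection*{Step A: holomorphic planes}

Write $\lambda_F=t\,d\theta$ on the end $\{t\ge1\}$ of $F$. Let $\varphi:F\to[0,\infty)$ vanish outside this end, and be a function of $t$ with $\varphi''>0$ for $t>1$. Consider the domain $V=\{\varphi+p^2\le1\}$. The torus $\partial V\cap\{p=0\}$ is a Morse--Bott circle of Reeb orbits $\gamma_q$, $q\in S^1$, parallel to the end of $F$. The linearized flow is the positive shear $\dot q=-cp$. So the perturbed Conley--Zehnder indices in the framing $\partial_q$ are $0$ and $1$.

Where $p\ne0$, the Reeb field has nonzero $q$-component. A small generic perturbation of $\partial V$, flat along $\{p=0\}$, preserves this and makes the orbits in $\{p\neq0\}$ nondegenerate. Since $\pi_1(F)$ is free and the end is not contractible, we conclude:
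\begin{equation}\label{e:orbits}
\parbox{0.85\textwidth}{No closed Reeb orbit is contractible in $E$, and the only closed orbits freely homotopic in $E$ to $\gamma_0$ are the $\gamma_q$.}
\end{equation}
Shrink $V$ by the Liouville flow so that $V\subset O$. Choose $\epsilon$ so that $f|_V$ is homotopic to the inclusion and $L\subset\Int f(V)$. These are the only uses of smallness in this subsection.

Compactify $E$ to $\Sigma\times S^2$ as in Proposition \ref{p:filling}, by adding a sphere $S$ and two sections. Denote their union by $D_\infty$. We change the symplectic form only outside a large compact set containing $V\cup f(V)$, and we use almost complex structures that are the product structure outside this set.

For $e\in\{\id,f\}$, the manifold $(\Sigma\times S^2)\setminus e(L)$ has the negative end $e(V\setminus L)$. Let $\cM(e,J)$ be the space of $J$-planes in it that are asymptotic to one of the $e(\gamma_q)$, have intersection number $1$ with $S$, and miss the two sections.

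\begin{lemma}\label{l:planes}
The planes in $\cM(e,J)$ are embedded and pairwise disjoint, and their nonzero normal deformations vanish nowhere. The asymptotic orbit defines a finite covering $\cM(e,J)\to S^1$. For some $J$, the space $\cM(f,J)$ is nonempty.
\end{lemma}

\begin{proof}
Straighten a plane $u$ asymptotic to $e(\gamma_q)$, and close it up by adding $e(G\times\{(q,0)\})$. The result is a closed curve $C_u$ with the genus of $\Sigma$. Near $e(L)$ it is an embedded symplectic surface, so it is holomorphic for some tame almost complex structure. Its intersection numbers with $D_\infty$ show that $[C_u]=[\Sigma\times\mathrm{pt}]$. By adjunction, $C_u$ is embedded, and hence so is $u$.

Since $C_u\cdot C_u=0$, the framing $e_*\partial_q$ extends over the normal bundle of $u$. So (H2) applies. It gives the assertion on deformations, and shows that $\cM(e,J)\to S^1$ is a local diffeomorphism. Planes with different orbits are disjoint, because $C_u\cdot C_{u'}=0$ and their closing pieces are disjoint. Distinct planes with the same orbit are also disjoint, since an intersection would persist when one of them is moved to a nearby orbit.

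Next consider a limit building of such planes. We allow $J$ to vary in a compact family. For $e=\id$ we also allow the neck along $f(\partial V)$ to be stretched; the top level then lies in the complement of $f(L)$. Since $f$ is exact, the Liouville form of the negative end of the top level extends to a primitive on the complement of $D_\infty$. By Stokes' theorem, every nonconstant top component meets $D_\infty$. No component covers a section, as the sections have positive genus. No component covers $S$, as the total intersection with the sections is zero. So there is exactly one nonconstant top component, and it meets $D_\infty$ once, at a point of $S$.

Suppose this component had two or more ends. The building has genus zero and one end, so one of them would be capped by a disc in $E$. This contradicts \eqref{e:orbits}. Hence the top component is a plane, and by \eqref{e:orbits} it is asymptotic to an orbit of the Morse--Bott circle.

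If the neck is not stretched, the lower levels connect two orbits of equal action and are trivial. This proves compactness, also in families. The space $\cM(\id,J)$ is nonempty when $J$ makes $(\Sigma\setminus G)\times\{(0,0)\}$ holomorphic. By compactness and regularity it is nonempty for every $J$. Now stretch the neck along $f(\partial V)$, which is possible because $L\subset\Int f(V)$. The top level of a limit is an element of $\cM(f,J)$, for the limiting $J$.
\end{proof}

\subsubsection*{Step B: a hypersurface containing $f(L)$}

Identify $F\times S^1$ with $\{p=0\}\subset E$.

\begin{lemma}\label{l:wall}
There is an embedding $w:F\times S^1\to E$ such that:
\begin{enumerate}
\item $w=f$ near $L$, and $w$ is the inclusion outside a compact set;
\item every $w(F\times\{q\})$ is symplectic;
\item $w$ is homotopic to the inclusion by a compactly supported homotopy.
\end{enumerate}
\end{lemma}

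\begin{proof}
Take a component of $\cM(f,J)$, and let $\ell\ge1$ be its degree over $S^1$. By Lemma \ref{l:planes}, its planes foliate a properly embedded hypersurface in the complement of $f(L)$. They meet $S$ transversally, along an embedded loop in $T^*S^1\subset S$. Sliding this loop along the planes to the negative end shows that it has degree $\ell$ in $q$. An embedded loop in an annulus has degree $0$ or $\pm1$. So $\ell=1$, and the planes are indexed by $q\in S^1$.

Straighten them by (H1) and add $f(L)$. Near $f(L)$ the leaves are now pieces of the surfaces $f(F\times\{q\})$. Near $S$ the leaves are graphs $x\mapsto(x,c_x(q))$, where the $c_x$ are embedded loops of degree one in $T^*S^1$ depending smoothly on $x\in\Sigma$. Such loops are isotopic to the zero section. Far out in $F$, replace $c_x$ by a slowly varying family of embedded loops that is eventually $q\mapsto(q,0)$. The leaves remain symplectic for the original form on $E$.

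We now have a hypersurface in $E$ with given parametrizations near $f(L)$ and at infinity. The part in between is a bundle of annuli over $S^1$, whose monodromy is a power of a Dehn twist. The $q$-circles at its two boundary tori differ by that power of the core circle. Both are freely homotopic in $E$ to the factor $S^1$, and the core has infinite order in $\pi_1(E)$. So the monodromy is trivial, and we obtain $w$ with (1) and (2).

As $w=f$ near $L$, the map $w$ is freely homotopic to the inclusion. With a base point at infinity, it therefore acts on $\pi_1(F)\times\ZZ$ by a conjugation that fixes the loop around the end of $F$. This must be conjugation by a power of that loop. We remove it by precomposing $w$ with Dehn twists around the end. Then (3) holds, because $E$ is aspherical and $F\times S^1$ has one end.
\end{proof}

\subsubsection*{Step C: filling in the two sides}

\begin{proof}[Proof of Theorem \ref{t:periodic}]
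Since $f$ is exact, $w^*\lambda=\lambda_F+\beta+dS_0$, where $S_0$ is compactly supported and $\beta$ has compact support in $(F\setminus G)\times S^1$. Apply Moser's argument on each $F\times\{q\}$, using the restriction of $\beta$ as the primitive. After this reparametrization,
\[
w^*\lambda=\lambda_F-H\,dq+dS_1 ,
\]
where $S_1$ is compactly supported and $H$ has compact support in $(F\setminus G)\times S^1$. Now $\lambda_F-H\,dq$ is the restriction of $\lambda$ to the graph $\Gamma=\{p=H\}$. By the neighborhood theorem for hypersurfaces, $w$ extends to a symplectic embedding $j$ of a neighborhood of $\Gamma$, with $j=f$ near $L$ and $j=\id$ outside a compact set. Extend $j$ by the identity outside a larger compact set. After shrinking its domain, $j$ is an exact embedding homotopic to the inclusion, defined outside a compact subset of $E\setminus\Gamma$.

The primitive $\lambda_c=\lambda+c\,dq$ has Liouville field $Z_F+(p-c)\partial_p$. For $c\gg0$, the side $E_+=\{p>H\}$ contains its skeleton and is invariant under its negative flow. The same holds for $E_-=\{p<H\}$ and $\lambda_{-c}$. By (L3), we can choose domains $V_\pm\subset E_\pm$ of $(E,\lambda_{\pm c})$ whose interiors contain the set where $j$ is undefined.

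The hypersurface $j(\Gamma)$ separates $E$, by Lemma \ref{l:wall}(3). So the complement of $j(E\setminus(V_+\cup V_-))$ is a disjoint union of compact manifolds $X_\pm$ with boundaries $j(\partial V_\pm)$. Since $j$ is exact and homotopic to the inclusion, $j_*\lambda_{\pm c}-\lambda_{\pm c}$ is exact near $\partial X_\pm$. So $j_*\lambda_{\pm c}$ extends to a primitive on $X_\pm$. Near $\partial X_\pm$ the map $j^{-1}$ is homotopic to the inclusion into $E$, so it extends continuously over $X_\pm$. Proposition \ref{p:filling} now extends $j$ over $V_+$ and $V_-$.
\end{proof}

\subsection{The torus trick}

\begin{proof}[Proof of Theorem \ref{t:skeleton}]
We use the notation of Proposition \ref{p:bisection}. For an interval $I$ write $G_I=G\times I\times\{0\}$. Maps of the $(q,p)$-plane act on products with $F$ by the identity in the first factor.

If $F'$ is a domain of $F$ and $R>0$, then $F'\times[c,\infty)\times[-R,R]\subset\cC$ lies in the forward orbit of the compact set $F'\times\{c\}\times[-R,R]$, which is disjoint from $K$. Hence:
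\begin{equation}\label{e:proper}
\parbox{0.85\textwidth}{For $c>0$ the set $F'\times[c,\infty)\times[-R,R]$ is closed in $\wh W$, and it leaves every compact set as $c\to\infty$.}
\end{equation}

\emph{Choices independent of $f$.} Choose $q_0\in(0,1/4)$ with $G_{(0,4q_0]}\subset\Int W$, and a domain $F_0$ of $F$. Put
\[
A_0=K\cup G_{(0,2q_0]},\qquad T=F_0\times[\tfrac52q_0,\infty)\times[-1,1].
\]
The set $A_0$ is compact, $T$ is closed, and they are disjoint. Also $\Delta\cap A_0$ is a compact subset of $U$. So for small $\epsilon$,
\begin{equation}\label{e:small}
f(A_0)\cap T=\emptyset,\qquad f(\Delta\cap A_0)\subset U,\qquad f(K)\subset\Int W .
\end{equation}
Complete the segment $[q_0,3q_0]\times\{0\}$ to an embedded circle in the half-plane $\{q>0\}$, so close to the segment that its product with $G$ lies in $\Int W$. Choose an area-preserving tubular neighborhood
\[
\kappa:S^1\times(-\delta,\delta)\to(0,\infty)\times\RR
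\]
of this circle, with $\kappa(q\bmod1,p)=(q,p)$ near the segment.

\emph{Wrapping and unwrapping.} For small $\epsilon$, the map $\kappa^{-1}f\kappa$ is defined on a fixed neighborhood of $L$ in $F\times T^*S^1$, and is as close to the inclusion as we like. It is exact, because $\kappa^*\lambda$ differs from $\lambda_F-p\,dq$ by a closed form. By Theorem \ref{t:periodic}, it agrees near $L$ with some $g\in\Symp_c(F\times T^*S^1)$.

Let $\tilde g$ be the lift of $g$ to $F\times\RR^2$ that is close to the identity along $G_\RR$. For small $\epsilon$,
\begin{equation}\label{e:lift}
\tilde g=f\ \text{ near }G_{[q_0,3q_0]},\qquad \tilde g(G_{[q_0,\infty)})\subset\cC,\qquad \tilde g(G_{[3q_0,\infty)})\subset T .
\end{equation}
We now fix $\epsilon$. All further choices may depend on $f$.

\emph{Returning to the identity.} Let $g$ be supported in the interior of $F'\times S^1\times[-R,R]$. Outside the preimage of this interior, $\tilde g$ is a translation in $q$ by an integer $n$. Everywhere, $\tilde g$ changes $q$ by at most some constant $b$. Let $q_1$ be large, and put
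\[
\chi_1(q,p)=(q,p+\tau(q)),
\]
where $\tau$ increases from $0$ for $q\le q_1$ to $R$ for $q\ge q_1+1$. Near $G_{[q_1+1,\infty)}$, the map $\tilde g\chi_1$ is the translation by $(n,R)$. Let $\chi_2$ be an area-preserving diffeomorphism of the plane that is the identity for $q\le q_1+b+2$ and is the translation by $(-n,-R)$ for large $q$. We take it to be a shear like $\chi_1^{-1}$, followed by the cotangent lift of a diffeomorphism of $\RR$ that differs from the identity only further out. Define
\[
e=\begin{cases} f&\text{near }A_0\cup G_{[q_0,3q_0]},\\ \chi_2\,\tilde g\,\chi_1&\text{near }G_{[q_0,\infty)}.\end{cases}
\]
The two formulas agree on the overlap by \eqref{e:lift}. So $e$ is a symplectic immersion near $A$, equal to the inclusion outside a compact set.

Each formula is injective. To see that $e$ is injective on $A$, it remains to check that $e(G_{[3q_0,\infty)})$ misses $f(A_0)$. The set $e(G_{[3q_0,q_1]})$ lies in $T$, which misses $f(A_0)$ by \eqref{e:small}. The set $e(G_{[q_1,\infty)})$ lies in $F'\times[q_1-b,\infty)\times[-R,R]$, which misses $f(A_0)$ for large $q_1$ by \eqref{e:proper}. Hence $e$ embeds a neighborhood of $A$.

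Since $\wh W\setminus A$ is subcritical, Corollary \ref{c:extension} gives $h_0\in\Symp_c(\wh W)$ equal to $e$ near $A$. As $\Delta\subset A$,
\[
h_0(\Delta)\subset f(\Delta\cap A_0)\cup\cC\subset U .
\]
So $h_0$ is trivial in $\wh W$, by Corollary \ref{c:criterion}.

\emph{Shrinking the support.} By exactness and \eqref{e:small}, there is a primitive $\lambda'=\lambda+dH$, with $H$ supported in $\Int W$, such that $f^*\lambda'=\lambda$ near $K$. Let $Z'$ be its Liouville field. The maps
\[
h_t=(Z')^{-t}\circ h_0\circ Z^t
\]
form a compactly supported symplectic isotopy. Each agrees with $f$ near $K$, since $f$ carries $Z$ to $Z'$ there and $K$ is invariant. For large $t$, the map $h=h_t$ is supported in $\Int W$. It is trivial in $\Int W$ by (L4).
\end{proof}

\subsection{Conclusion of Theorem \ref{t:main} and Corollary \ref{c:main}}

Let $f\in\Symp(M,\w)$ be $C^0$-close to the identity. Short geodesics give a cylinder from any loop $\gamma$ to $f(\gamma)$. Its symplectic area depends only on the homology class of $\gamma$, and so defines a class $\Fl(f)\in H^1(M;\RR)$. For small maps we have $\Fl(fg)=\Fl(f)+\Fl(g)$. If $f$ is the endpoint of a $C^0$-small symplectic isotopy, then $\Fl(f)$ is the flux of that isotopy. The following estimate is a form of the Benci--Sikorav argument \cite{Sik}.

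\begin{lemma}\label{l:flux}
There is $C>0$ such that $|\Fl(f)|\le C\,d_{C^0}(f,\id)$ for all $f$ sufficiently $C^0$-close to the identity.
\end{lemma}

\begin{proof}
Choose embedded loops spanning $H_1(M;\RR)$. Each has a neighborhood modeled on a neighborhood of $S^1\times\{0\}$ in $T^*S^1\times\CC$, so it is homotopic to a loop $\gamma$ on a Lagrangian torus $T^2$. In a Weinstein neighborhood, $f(T^2)$ lies in $\{|p|\le C'd_{C^0}(f,\id)\}\subset T^2\times\RR^2$. Let $c\in\RR^2=H^1(T^2;\RR)$ be the class of $f^*(p\,dq)$. The translate of $f(T^2)$ by $-c$ is a closed exact Lagrangian in $T^*T^2$, so it meets the zero section \cite{Gro}. Hence $|c|\le C'd_{C^0}(f,\id)$. Finally, $\Fl(f)(\gamma)=\pm c(\gamma)$ by Stokes' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix a polarization as in Proposition \ref{p:pol}. Suppose first that $\Fl(f)=0$. If $f$ is close to the identity, then $f|_W$ is an exact embedding into $M\setminus D\subset\wh W$. Let $h$ be given by Theorem \ref{t:skeleton}, and let $h_s$ join $\id$ to $h$ in $\Symp_c(\Int W)$. Extend these maps to $M$ by the identity. Then $g=h^{-1}f$ lies in $\Stab(K)$. By Theorem \ref{t:stab}, there is an isotopy $g_s$ from $\id$ to $g$ that is the identity near $K$.

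The path $h_sg_s$ joins $\id$ to $f$. Every loop in $M$ can be pushed off $D$, and then flowed to a loop $\gamma$ arbitrarily close to $K$. The trace of $\gamma$ stays in $W$, so the flux on $\gamma$ is $\int_\gamma(f^*\lambda-\lambda)=0$. Thus the path has zero flux.

In general, let $\psi_s$ be the flow of the vector field $\w$-dual to the harmonic representative of $\Fl(f)$. By Lemma \ref{l:flux}, the map $\psi_1^{-1}f$ is within a constant multiple of $d_{C^0}(f,\id)$ of the identity. It satisfies $\Fl(\psi_1^{-1}f)=0$. So $f$ is joined to the identity by an isotopy of flux $\Fl(f)$, and Lemma \ref{l:flux} gives the bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
By Theorem \ref{t:main}, $\Symp_0$ is a $C^0$-open subgroup of $\Symp$. Hence it is also closed, which is (1).

The flux bound shows that the homomorphism $\Symp_0\to H^1(M;\RR)/\Gamma_\w$ is $C^0$-continuous at the identity, hence everywhere. Its kernel is $\Ham$ \cite{Ban}. Its target is Hausdorff, because $\Gamma_\w$ is discrete \cite{Ono}. So $\Ham$ is closed in $\Symp_0$. Together with (1) and the Eliashberg--Gromov theorem, this gives (2).

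The metric $d_{C^0}$ is right-invariant. So two symplectomorphisms at distance less than $\epsilon$ have the same mapping class. Assigning to a symplectic homeomorphism the class of any symplectomorphism at distance less than $\epsilon/2$ from it gives (3).
\end{proof}

\section{Further discussion}

\subsection{Weinstein domains}

For maps that already have compact support, the torus trick is not needed. Let $W$ be any four-dimensional Weinstein domain, and use (L1) to identify its completion with a manifold as in Proposition \ref{p:bisection}. The set $\Delta\cap W$ is a compact subset of $U$. So Corollary \ref{c:criterion} and (L4) give the following; compare the discussion of $A_n$ Milnor fibers in \cite[Section 5]{AMW}.

\begin{corollary}
Let $W$ be a four-dimensional Weinstein domain. Every element of $\Symp_c(\Int W)$ that is sufficiently $C^0$-close to the identity is trivial in $\Int W$.
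\end{corollary}

\subsection{$C^0$-small isotopies}

The isotopy in Theorem \ref{t:main} has small flux, but we have no bound on its $C^0$-size. Control is lost each time Moser's argument is used, and again when the Liouville flow shrinks a support. In particular, the proof does not settle the following question, which is also discussed in \cite{AMW}.

\begin{question}
Is the symplectomorphism group of a closed symplectic four-manifold locally path-connected in the $C^0$-topology?
\end{question}

\subsection{Other dimensions}

Wrapping and unwrapping make sense in every dimension. Proposition \ref{p:filling} and Theorems \ref{t:stab} and \ref{t:periodic}, however, depend on positivity of intersections. Our argument therefore gives no information on Question \ref{q:main} in dimension six or more.

\end{document}
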